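\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}

\title{Periodically forced dissipative star equations are hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the work of Ma\~n\'e, Palis, Aoki and Hayashi, a diffeomorphism of a closed manifold that is $C^1$ stable, or whose periodic orbits are robustly hyperbolic (a star system), has a hyperbolic chain recurrent set. For dissipative partial differential equations, stability theory has provided sufficient conditions. We prove the necessity of hyperbolicity for time-periodic dissipative evolution equations on a Hilbert space with backward uniqueness. The star property, $\Omega$-stability and hyperbolicity of the chain recurrent set are equivalent, for perturbations of the nonlinearity that are small in the time-integrated $C^1$ norm. No inertial manifold, spectral gap or compactness of the linearization is assumed, so both the two-dimensional Navier--Stokes equations and damped wave equations are covered. The same equivalence holds for dissipative maps of a Hilbert space.
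\end{abstract}

\section{Introduction}

Palis and Smale \cite{PS} conjectured that stability of a dynamical system is characterized by hyperbolicity. For diffeomorphisms in the $C^1$ topology, sufficiency is due to Robbin and Robinson \cite{R1,R2}, and necessity to Ma\~n\'e \cite{M2} and, for $\Omega$-stability, to Palis \cite{P}. Necessity is proved through the \emph{star property}: all periodic orbits of all nearby systems are hyperbolic. Aoki \cite{A} and Hayashi \cite{H1} showed that this property alone implies Axiom A and the absence of cycles. Flows were treated in \cite{H2,GW}, and a class of noninvertible maps in \cite{AMS}.

Star flows with singularities need not be hyperbolic. Bonatti and da Luz \cite{BdL} proved that generically they are multi-singular hyperbolic. Bohorquez, da Luz and Jaque \cite{BdLJ} identified what genericity is needed for. Once the indices of the nearby periodic orbits are controlled, their domination extends to the limit set, and the ergodic closing lemma excludes every measure that could obstruct hyperbolicity. We carry this scheme to infinite dimensions.

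A dissipative evolution equation usually has a compact attractor, and there is a theory of stability for such attractors. Morse--Smale systems are stable \cite{HMO}, and hyperbolic sets have the shadowing property \cite{CLP,SW}. Berger and Rovella \cite{BR} and Berger and Kocsard \cite{BK}, who study inverse limits of finite-dimensional maps, single out partial differential equations as a setting in which this theory is still undeveloped. To our knowledge, the necessity part of the stability conjecture is open there.

\vskip 2mm
\emph{Question. Does a stable dissipative evolution equation have a hyperbolic chain recurrent set?}
\vskip 2mm

The question does not reduce to finite dimensions, since the attractor of a parabolic equation may lie in no finite-dimensional Lipschitz manifold \cite{EKZ}. Some compactness is also needed, since there are structurally stable linear operators that are not hyperbolic \cite{BM}; see \cite{Ti} for a nonlinear theory in that direction.

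We consider equations
\begin{equation}\label{eq}
u'=Au+F(t,u)+G(t,u)
\end{equation}
on a Hilbert space, with period $1$ in $t$. The equation under study is the one with $G=0$, and perturbations are measured by $\|G\|=\int_0^1\|G(t,\cdot)\|_{C^1}\,dt$. We assume that its period map is \emph{dissipative} on a compact invariant set $\cA$, such as the global attractor. This means that $\cA$ is isolated, that the derivative of some iterate is a compact operator plus a contraction, and that backward uniqueness holds (Definition~\ref{d.diss}). These are standard properties of dissipative reaction--diffusion systems, of the two-dimensional Navier--Stokes equations and of the damped sine-Gordon equation, with smooth periodic forcing \cite{Ha,He,Te}. Our first result answers the question in this setting.

\begin{theorem}\label{T1}
Suppose that the period map of \eqref{eq} with $G=0$ is dissipative on $\cA$. The following are equivalent:
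\begin{itemize}
\item[(i)] the equation has the star property;
\item[(ii)] the equation is $\Omega$-stable;
\item[(iii)] the chain recurrent set of the period map in $\cA$ is hyperbolic.
\end{itemize}
In this case the chain recurrent set is the closure of the periodic points, and it is a finite union of isolated chain transitive sets without cycles.
\end{theorem}

The second result is the corresponding statement for maps.

\begin{theorem}\label{T2}
Let $f$ be a map of a Hilbert space that is dissipative on $\cA$. With respect to $C^1$ perturbations of $f$, the star property, $\Omega$-stability and hyperbolicity of the chain recurrent set are equivalent.
\end{theorem}

The third is the counterpart of Ma\~n\'e's theorem.

\begin{theorem}\label{T3}
In either setting, a system that is structurally stable on $\cA$ has a hyperbolic chain recurrent set.
\end{theorem}

The perturbations $G$ are arbitrary $C^1$ maps of the phase space, so they may be nonlocal in the space variable, and they depend on time. We do not treat perturbations restricted to local nonlinearities or to the supremum norm in $t$, nor autonomous perturbations of autonomous equations.

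Section~\ref{S2} contains the definitions and the standard tools. Section~\ref{S3} proves Theorem~\ref{T4}, which derives hyperbolicity from a bound on the number of periodic orbits under finite-dimensional perturbations. Section~\ref{S4} deduces Theorems~\ref{T1}, \ref{T2} and \ref{T3} from it.

\section{Basic definitions and preliminaries}\label{S2}

Let $H$ be an infinite-dimensional separable real Hilbert space and $\cO\subset H$ an open ball. Let $\cC$ be the space of bounded $C^1$ maps $\cO\to H$ with bounded and uniformly continuous derivative, with the $C^1$ norm. A \emph{complete orbit} is an orbit indexed by $\ZZ$.

\begin{defi}\label{d.diss}
A map $f\in\cC$ is \emph{dissipative} on a compact set $\cA=f(\cA)$ if:
\begin{itemize}
\item every complete orbit in some fixed neighborhood of $\cA$ lies in $\cA$;
\item for some $n\geq1$, each $Df^n(x)$, $x\in\cA$, is the sum of a compact operator and an operator of norm less than $1$;
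\item $f$ is injective on a neighborhood of $\cA$, and each $Df(x)$, $x\in\cA$, is injective with dense range.
\end{itemize}
\end{defi}

We fix such an $f$ and a small closed neighborhood $N=\{x:\dist(x,\cA)\leq r_*\}$. Note that $f|_\cA$ is a homeomorphism. For $g$ near $f$, let $\cA(g)$ be the union of the complete $g$-orbits in $N$. Periodic points, the nonwandering set $\Omega(g)$ and the chain recurrent set $\mathfrak R(g)$ always refer to $g|_{\cA(g)}$. The constant $K\geq1$ bounds the derivatives of all maps near $f$.

\begin{lemm}\label{l.comp}
If $r_*$ is small, there are a neighborhood $\cU$ of $f$ and integers $m_0,k_0,D$ such that:
\begin{itemize}
\item[(a)] For $g\in\cU$ and $x\in N$, the operator $Dg^{m_0}(x)$ has essential norm at most $1/2$, and multiplies $k$-dimensional volumes by at most $1/2$ for $k\geq k_0$.
\item[(b)] Each $\cA(g)$, $g\in\cU$, is a compact subset of the interior of $N$. If $g_n\to g$ in $\cU$ and $x_n\in\cA(g_n)$, a subsequence of $(x_n)$ converges to a point of $\cA(g)$.
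\item[(c)] $\cA$ can be covered by $O(r^{-D})$ sets of diameter less than $r$, as $r\to0$.
\end{itemize}
\end{lemm}

\begin{proof}
These arguments are classical \cite{MP,Ha}. By compactness of $\cA$, there are $m_0$ and an orthogonal projection $\Pi$ of finite rank with $\|(I-\Pi)Df^{m_0}\|<1/4$ on $\cA$. So $(I-\Pi)g^{m_0}$ is $\frac12$-Lipschitz on each ball $B(x,2r_*)$, $x\in\cA$. This gives (a).

It also shows that $g^{m_0}$ at least halves the Kuratowski measure of noncompactness of every subset of $N$. Thus $\cA(g)$ is precompact. The set $\bigcup_{n\geq l}\cA(g_n)$ has a measure of noncompactness independent of $l$, and lies within $o(1)$ of its image under $g^{m_0}$ as $l\to\infty$. So it is precompact too. Taking limits of complete orbits and shrinking $\cU$ gives (b).

Finally, $f^{m_0}$ sends a subset of $\cA$ of small diameter $r$ into a bounded number of sets of diameter $3r/4$. Iterating gives (c).
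\end{proof}

A point $x$ of period $p$ is \emph{hyperbolic} if $Dg^p(x)$ has no spectrum on the unit circle. Its \emph{index} is the dimension of its \emph{unstable} space. By Lemma~\ref{l.comp}, the index is less than $k_0$, and the essential spectral radius of $Dg^p(x)$ is at most $2^{-p/m_0}$. If all points of $\Fix(g^n)$ are hyperbolic, then they are finite in number. The same then holds near $g$, with the same number of points of each index. We write $P_k$ for the closure of the set of hyperbolic periodic points of $f$ of index $k$.

\begin{defi}
A compact invariant set $\Lambda\subset\cA$ is \emph{hyperbolic} if it carries a continuous family of closed subspaces $E(x)$ of finite codimension, with $Df(x)E(x)\subset E(f(x))$, such that for some $n$ and all $x\in\Lambda$:
\begin{itemize}
\item $\|Df^n(x)|_{E(x)}\|<1$;
\item the induced map $H/E(x)\to H/E(f^n(x))$ has an inverse of norm less than $1$.
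\end{itemize}
\end{defi}

Continuity refers to the norm distance between orthogonal projections. The graph transform provides an invariant expanded complement of $E$, so this is the usual notion. We identify $H/E$ with $E^\perp$.

We now specify the equations. The operator $A$ generates a strongly continuous semigroup on $H$. There are a Banach space $H_-\supset H$ and $\alpha\in[0,1)$ such that $e^{tA}$ extends to operators $H_-\to H$, strongly continuous in $t>0$ and of norm $O(t^{-\alpha})$ as $t\to0$. For wave equations, $H_-=H$ and $\alpha=0$. The map $F\colon\RR\times H\to H_-$ is $1$-periodic in $t$, and $F$ and $D_uF$ are bounded and uniformly continuous on bounded sets. For $G=0$, the mild solutions starting in $\cO$ are assumed to exist and to be uniformly bounded on $[0,1]$.

Let $\cG$ be the space of $1$-periodic maps $G\colon\RR\times H\to H$ such that $G$ and $D_uG$ are bounded and uniformly continuous, with the norm
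$$\|G\|=\int_0^1\Big(\sup_u|G(t,u)|+\sup_u\|D_uG(t,u)\|\Big)\,dt .$$
By the singular Gronwall inequality \cite{He}, the period map $f_G\in\cC$ is defined for small $\|G\|$ and depends continuously on $G$. In the setting of Theorem~\ref{T2} we put instead $\cG=\cC$ and $f_G=f+G$.

\begin{defi}
In either setting, the system $f=f_0$
\begin{itemize}
\item has the \emph{star property} if all periodic points of $f_G$ are hyperbolic for all small $G$;
\item is \emph{$\Omega$-stable} if, for all small $G$, the shifts on the complete orbits in $\Omega(f)$ and in $\Omega(f_G)$ are topologically conjugate;
\item is \emph{structurally stable on $\cA$} if the same holds for $\cA$ and $\cA(f_G)$.
\end{itemize}
\end{defi}

When $f_G$ is injective, the complete orbits in these sets can be identified with their initial points. All our perturbations will first be made in the following class.

\begin{defi}
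A \emph{kick} is a map $\kappa=\mathrm{id}+h\circ\Pi$, where $\Pi$ is the orthogonal projection onto a finite-dimensional subspace $V$, and $h\colon V\to V$ is smooth and bounded together with each of its derivatives. Its \emph{size} is $\|h\|_{C^1}$. We write $\kappa f$ for $\kappa\circ f$.
\end{defi}

Compositions and convex combinations of kicks are kicks. A kick of size less than $1$ is a diffeomorphism, so $\kappa f$ is injective on $N$. The next lemma includes a version of Franks' lemma \cite{F}.

\begin{lemm}\label{l.kick}
Let $w_1,\dots,w_q$ be distinct isolated points of a compact set $\Gamma\subset H$, and put $d_t=\min\{1,\dist(w_t,\Gamma\setminus\{w_t\})\}$. Either of the following can be achieved by a kick of size at most $C\e$ that is the identity near the rest of $\Gamma$, where $C$ is an absolute constant:
\begin{itemize}
\item[(a)] $\kappa(w_t)=w_t+e_t$, for given vectors with $|e_t|\leq\e d_t$;
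\item[(b)] $\kappa(w_t)=w_t$ and $D\kappa(w_t)=I+R_t$, for given finite rank operators with $\|R_t\|\leq\e$.
\end{itemize}
\end{lemm}

\begin{proof}
Choose $V$ containing the $w_t$, the $e_t$ and the ranges of $R_t$ and $R_t^*$, and so large that $\Gamma$ is within $\min d_t/10$ of $V$. Multiply $e_t$, or $R_t(\cdot-w_t)$, by a radial bump function supported in $B(w_t,d_t/3)\cap V$, and sum over $t$.
\end{proof}

For a periodic pseudo-orbit $(y_t)_{t\in\ZZ/p}$ of $g$, we call $w_t=g(y_{t-1})$ the \emph{arrival point}, $|y_t-w_t|$ the \emph{jump}, and $\min\{1,\min_{s\neq t}|w_s-w_t|\}$ the \emph{clearance} at time $t$. If each jump is at most $\e$ times its clearance, Lemma~\ref{l.kick} makes $(y_t)$ an orbit of $\kappa g$, with $\kappa$ of size at most $C\e$.

The next statement is the usual consequence of an exponential dichotomy \cite[Section 7.6]{He}. One inverts the linear difference operator by its Green function and applies the contraction principle.

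\begin{lemm}\label{l.perron}
Given $K_0\geq1$ and $\lambda_0<1$, there are $C,c>0$ and $\lambda<1$ with the following property. Let $L_t$, $t\in\ZZ$, be operators of norm at most $K_0$, and $E_t$ closed subspaces of codimension $k$ with $L_tE_t\subset E_{t+1}$. Suppose that every product of $n$ consecutive $L_t$ has norm at most $K_0\lambda_0^n$ on these subspaces, and an inverse of norm at most $K_0\lambda_0^n$ on the quotients. Let $h_t$ be $c$-Lipschitz on $\overline B(0,\rho)$, with $|h_t(0)|\leq c\rho$. Then
$$\xi_{t+1}=L_t\xi_t+h_t(\xi_t)$$
has a unique solution in $\overline B(0,\rho)$, and $|\xi_t|\leq C\sup_s\lambda^{|t-s|}|h_s(0)|$. If the data are periodic and $C^1$, the solution is periodic and hyperbolic of index $k$.
\end{lemm}

\begin{lemm}[Shadowing; compare \cite{CLP,SW}]\label{l.shadow}
For a hyperbolic set $\Lambda$ there are $\rho_0>0$, $C\geq1$ and $\lambda<1$ such that the following hold for $g$ near $f$ and for sequences in the $\rho_0$-neighborhood of $\Lambda$.
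\begin{itemize}
\item[(a)] A finite or infinite pseudo-orbit $(y_t)$ with jumps $\delta_t\leq\rho_0$ is shadowed by an orbit $(z_t)$ with $|z_t-y_t|\leq C\sup_s\lambda^{|t-s|}\delta_s$. If $(y_t)$ is $p$-periodic, so is $(z_t)$.
\item[(b)] Two orbits that are $\rho_0$-close on $[-n,n]$ are $C\lambda^n$-close at time $0$.
\item[(c)] Periodic orbits are hyperbolic, with index the codimension of $E$ at the nearby points of $\Lambda$.
\end{itemize}
\end{lemm}

This follows from Lemma~\ref{l.perron}. One takes for $L_t$ the derivative at a nearest point of $\Lambda$, corrected by an operator close to $I$ so that it preserves the spaces $E$, and puts $h_t=0$ outside the given time interval.

Suppose that $P_k$ is hyperbolic. Smale's spectral decomposition then holds with its usual proof, which we recall. For small $\delta$, density of the periodic points splits $P_k$ into finitely many open and closed $\delta$-chain classes, and every finite $\delta$-chain in $P_k$ extends to a periodic one. By (a) and (c), the latter is shadowed by a periodic orbit in $P_k$. By (b), each class is therefore chain transitive and contains every complete orbit that stays close to it.

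We call these classes \emph{basic pieces}. Pieces of different indices are disjoint, because $E(x)$ is the space of vectors with bounded forward orbit. If $\Lambda$ is a finite union of pieces and $U$ is a small closed neighborhood of it, then for small $\delta$
\begin{equation}\label{e.iso}
\text{every bi-infinite $\delta$-pseudo-orbit of $f$ in $U$ stays within $C\delta$ of $\Lambda$.}
\end{equation}
A \emph{passage} of an orbit is a maximal interval of times spent in $U$. The remaining times are \emph{free}.

\section{Bounded periodic counts and hyperbolicity}\label{S3}

We say that $f$ has \emph{bounded periodic counts} if there is $\e_0>0$ such that, for each $n$, the number of hyperbolic points in $\Fix((\kappa f)^n)$ is bounded over all kicks of size less than $\e_0$. This section is devoted to the following theorem, whose hypothesis is assumed throughout.

\begin{theorem}\label{T4}
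If $f$ is dissipative on $\cA$ and has bounded periodic counts, then $\mathfrak R(f)=\bigcup_{k<k_0}P_k$. This set is hyperbolic and its basic pieces have no cycles.
\end{theorem}

As in \cite{BdLJ}, we extend the domination from periodic orbits to their limits, and test hyperbolicity on ergodic measures by closing them. The indices are controlled by Ma\~n\'e's induction \cite{M2}, together with the counting of periodic points used in \cite{F,A,H1}.

Two parts of the classical argument depend on the dimension. The first is the estimate on periodic orbits due to Liao and Ma\~n\'e \cite{L,M1}, which we prove with constants independent of the dimension. The second is the closing lemma \cite{Pu,M1}. We steer orbits only in a finite-dimensional quotient. The remaining error is removed by a stable manifold when there is domination (Proposition~\ref{p.erg}), and by a duality argument when there is none (Proposition~\ref{p.free}).

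\begin{lemm}\label{l.star}
For all sufficiently small kicks, every periodic orbit of $\kappa f$ is hyperbolic. The number of points of index $k$ in $\Fix((\kappa f)^n)$ does not depend on $\kappa$.
\end{lemm}

\begin{proof}
Note first that any periodic orbit can be made hyperbolic by an arbitrarily small kick. It suffices to use Lemma~\ref{l.kick}(b) with a small multiple of the spectral projection of the unit circle.

Suppose that $g=\kappa f$, with $\kappa$ of size less than $\e_0/2$, has a nonhyperbolic point $x$ of minimal period $p$. After an arbitrarily small kick, $Dg^p(x)$ has a root of unity as an eigenvalue. Take $\xi\neq0$ fixed by a power of $Dg^p(x)$, and let $n$ be the least multiple of $p$ with $Dg^n(x)\xi=\xi$. Given $J$, consider the points
$$g^t(x)+sj\,Dg^t(x)\xi,\qquad 0\leq t<n,\quad 1\leq j\leq J .$$
As $s\to0^+$, their mutual distances are at least a constant times $s$, and they form $J$ periodic pseudo-orbits with jumps $o(s)$. Arbitrarily small kicks make them periodic and then hyperbolic. Since $n$ is fixed and $J$ is arbitrary, this contradicts the hypothesis.

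The numbers in the statement are now locally constant on a convex set of kicks.
\end{proof}

Along a periodic orbit, the derivative preserves the stable spaces $E_t$. For a time interval $J$, let $S_J$ be the restriction of the derivative along $J$ to the stable space, and $Q_J$ the induced invertible map of the quotients. Statements about $Q_J$ are void when the index is $0$.

\begin{lemm}\label{l.lin}
There are $C\geq1$, $b>0$ and $p_0$ such that every orbit of minimal period $p$ of $\kappa f$, with $\kappa$ small, satisfies:
\begin{itemize}
\item[(a)] for each partition of a period into consecutive intervals $J_1,\dots,J_q$,
$$\prod_l\|S_{J_l}\|\leq C^qe^{-bp}\qquad\text{and}\qquad\prod_l\|Q_{J_l}^{-1}\|\leq C^qe^{-bp};$$
\item[(b)] if $p\geq p_0$ and $J$ has length $m<p$, then $\|S_J\|\,\|Q_J^{-1}\|\leq C/m$.
\end{itemize}
\end{lemm}

\begin{proof}
An \emph{$\e$-modification} inserts a factor $I+R_t$ at each time of the period, with $R_t$ of finite rank and $\|R_t\|\leq\e$. By Lemmas~\ref{l.kick} and \ref{l.star}, there is a uniform $\e\in(0,1)$ such that all $\e$-modifications are hyperbolic. By connectedness they have the same index. Put $\eta=\e/8$.

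(a) Consider modifications acting within the spaces $E_t$, and let $B$ be the resulting period operator on $E_0$. The quotient maps are unchanged, so $B$ has spectral radius less than $1$. Choose $b$ with $e^b<\min\{1+\eta,2^{1/m_0}\}$. For $\e/2$-modifications the spectral radius is at most $e^{-bp}$. Otherwise it exceeds the essential spectral radius and is attained by an eigenvalue. Multiplying by $e^b$ along the orbit of a corresponding real line or plane then gives an $\e$-modification with spectral radius greater than $1$.

Let $B$ come from an $\e/4$-modification and put $\tilde B=e^{bp}B$. For real unit vectors $\xi,\ell\in E_0$, the function
$$\Upsilon(z)=z\,\langle\tilde B(I-z\tilde B)^{-1}\xi,\ell\rangle$$
is holomorphic on the unit disc. If $s\Upsilon(z)=1$, then $1/z$ is an eigenvalue of $(I+s\langle\cdot,\ell\rangle\xi)\tilde B$, with eigenvector $(I-z\tilde B)^{-1}\xi$. This is impossible for real $s$ with $|s|\leq\eta$. Thus $\eta\Upsilon$ omits the rays $(-\infty,-1]$ and $[1,\infty)$. Their complement is the conformal image of the disc under $2z/(1+z^2)$, so the Schwarz lemma gives $\eta|\Upsilon'(0)|\leq2$. Hence
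\begin{equation}\label{e.B}
\|B\|\leq(2/\eta)\,e^{-bp}.
\end{equation}

Now insert $I+s_lR_l$ between $J_l$ and $J_{l+1}$, where $s_l=\pm1$ and $R_l$ has rank one and norm $\eta$. Multiply the period operator by $s_1\cdots s_{q-1}$ and average over the signs. The result is $S_{J_q}R_{q-1}\cdots R_1S_{J_1}$, which therefore also obeys the bound \eqref{e.B}. The supremum of its norm over the $R_l$ is $\eta^{q-1}\prod\|S_{J_l}\|$. This proves the first inequality.

The second follows by applying the same argument to the inverse quotient maps, with $\e/2$ in place of $\e$. Indeed, $\|(I+R)^{-1}-I\|\leq2\|R\|$ when $\|R\|\leq1/2$.

(b) By (a), for $p\geq p_0$ the period maps $S$ and $Q$ satisfy $\|S\|,\|Q^{-1}\|\leq1/4$. Take operators $Y_t\colon E_t^\perp\to E_t$ of norm at most $1$, extended by zero on $E_t$, and insert $I+\eta Y_t$. This changes neither the stable spaces nor the maps $S_J,Q_J$. Let $B$ now be the modified period operator on $H$.

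If $|\xi-B\xi|\leq\eta|B\xi|$ for some $\xi\neq0$, there is $R$ of rank at most one with $\|R\|\leq\eta$ and $(I+R)B\xi=\xi$. This is excluded, so $\|(I-B)^{-1}\|\leq1+1/\eta$. The unstable space of $B$ is the graph of an operator $\Theta\colon E_0^\perp\to E_0$, and the off-diagonal block of $(I-B)^{-1}$ is
$$\Theta(I-Q)^{-1}-(I-S)^{-1}\Theta .$$
Its norm is at least $(\frac45-\frac13)\|\Theta\|$. So the operators $\Theta_t$ are uniformly bounded, at all base points and for all $(Y_t)$.

Let $X_t$ be the difference between the modified and the unmodified $\Theta_t$. Write $\mathcal T^nY=S_JYQ_J^{-1}$ for transport along an interval $J$ of length $n$. Invariance of the graphs gives $X_t=\mathcal TX_{t-1}+\eta Y_t$. Since $\|\mathcal T^p\|\leq1$, there is a uniform $C_1$ with
$$\Big\|\sum_{t=1}^p\mathcal T^{p-t}Y_t\Big\|\leq C_1 .$$
Taking a single nonzero term and varying the base point gives $\|\mathcal T^n\|\leq C_1$ for $n<p$. Next take $Y$ of norm one at time $p-m$ with $\mathcal T^mY\neq0$. Put $Y_{p-m+l}=\mathcal T^lY/\|\mathcal T^lY\|$ for $1\leq l\leq m$, and let the other terms be zero. We get $m\|\mathcal T^mY\|/C_1\leq C_1$. Finally, $\|\mathcal T^m\|=\|S_J\|\,\|Q_J^{-1}\|$, as one sees on operators of rank one.
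\end{proof}

Let $\Sigma_k$ be the set of limits of periodic points of index $k$ of maps $g_n=\kappa_nf$, where the sizes of the $\kappa_n$ tend to $0$. It is compact and invariant, and $P_k\subset\Sigma_k\subset\cA$. Given $m$, a \emph{$k$-periodic limit} is a weak limit of the uniform measures on $\{g_n^{lm}(x_n):0\leq l<p_n/m\}$, where the $x_n$ are such points and their minimal periods $p_n$ tend to infinity. It is an $f^m$-invariant measure on $\Sigma_k$.

\begin{prop}\label{p.dom}
There is an iterate $T=f^m$, and on each $\Sigma_k$ a continuous $Df$-invariant family $E_k$ of closed subspaces of codimension $k$, with the following properties. The maps $Q(x)$ induced by $DT(x)$ on the quotients are invertible, and the continuous functions
$$\chi^s_k=\log\|DT|_{E_k}\|,\qquad\chi^u_k=\log\|Q^{-1}\|$$
satisfy:
\begin{itemize}
\item[(a)] $\chi^s_k+\chi^u_k\leq-2$;
\item[(b)] both have integral at most $-2$ for every $k$-periodic limit, and mean at most $-2$ on the $T$-orbit of every periodic point of $f$ of index $k$;
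\item[(c)] if $j\geq k\geq1$, then $\chi^u_k\leq\chi^u_j$ on $\Sigma_j\cap\Sigma_k$.
\end{itemize}
Here $\chi^u_0$ is defined to be a constant so negative that (a) and (b) hold.
\end{prop}

\begin{proof}
Since $Df^n(x)$ is injective, its distance to the operators of rank at most $k_0$ is positive, uniformly in $x\in\cA$. Hence, for intervals $J$ of a fixed length and for small enough kicks, $\|S_J\|$ is bounded below. So is $\|Q_J^{-1}\|$.

Choose $m_1$ with $C/m_1\leq e^{-2}$ and $bm_1\geq\log C+3$. Lemma~\ref{l.lin}(b) gives (a) on all orbits of large period, for $m_1$ and hence for its multiples. For $m\geq m_1$, divide a period into $q=\lfloor p/m\rfloor$ intervals, all of length $m$ except the last. By Lemma~\ref{l.lin}(a) and the lower bounds just noted,
\begin{equation}\label{e.sum}
\sum_{l<q}\log\|S_{J_l}\|\leq-3q+O_m(1),\qquad\sum_{l<q}\log\|Q_{J_l}^{-1}\|\leq-3q+O_m(1).
\end{equation}
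Average over the starting point, with $m=m_1$. This gives the bound on the means in (b) for all orbits of $f$ whose period exceeds some $p_1$. By submultiplicativity, that bound persists for multiples of $m_1$.

Only finitely many orbits of $f$ have not been covered, and they are hyperbolic. Taking for $m$ a large multiple of $m_1$, we obtain both estimates for them, and (a) for their continuations.

Next, let $x_n\to x$ be as in the definition of $\Sigma_k$, with $k\geq1$ and stable spaces $E^n$. Fix $l$, and put $B_n=Dg_n^{lm}(x_n)$ and $c_n=\|Q_{[0,lm]}^{-1}\|^{-1}$. Then $B_n\to DT^l(x)$ and
$$\|B_n|_{E^n}\|\leq e^{-2l}c_n,\qquad|B_n\xi|\geq c_n\dist(\xi,E^n).$$
The first inequality shows that $c_n$ is bounded below. If $c_n\leq c_{n'}$, every unit vector of $E^n$ is thus within $e^{-2l}+o(1)$ of $E^{n'}$. For subspaces of equal finite codimension, this bounds the distance between their orthogonal projections. As $l$ is arbitrary, $(E^n)$ is a Cauchy sequence.

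Its limit $E_k(x)$ does not depend on the approximating sequence, since two sequences can be interlaced. It is therefore continuous in $x$. Invariance, invertibility of $Q$ and (a) pass to the limit, and \eqref{e.sum} gives the rest of (b).

For (c), observe that $|DT^n\xi|/|DT^n\xi'|\to0$ whenever $\xi\in E_k$ and $\xi'\notin E_k$, by (a). The same holds for $E_j$. So one of the two spaces contains the other, and $E_j\subset E_k$. Thus $H/E_k$ is a quotient of $H/E_j$, which gives the inequality.
\end{proof}

We turn to the closing arguments. The next lemma is a form of the linear step of the closing lemma. As in the approach of Mai \cite{Mai} and Wen \cite{W}, it moves a point while avoiding a set of obstacles.

Let $V$ be a finite-dimensional Euclidean space, $Z\subset V$ a nonempty closed set, and $M_l\colon H\to V$, $l\geq1$, bounded surjective operators. Fix $\e>0$. A \emph{step of order $l$} goes from $c$ to $c+M_le$. It is \emph{allowed} if, for some $r>0$,
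$$|e|<\e r\qquad\text{and}\qquad\big(c+M_l\overline B(0,r)\big)\cap Z=\emptyset .$$

\begin{lemm}\label{l.steer}
For each $\sigma>0$, every point of $V$ can be brought to distance less than $\sigma$ from $Z$ by finitely many allowed steps of strictly decreasing orders.
\end{lemm}

\begin{proof}
Let $O_l$ be the set of points for which this can be done with orders at most $l$. These sets are open and increasing. Suppose that $Y=V\setminus\bigcup O_l$ is nonempty, and let $W$ be the largest linear subspace with $Y+W=Y$. Since $\dist(Y,Z)\geq\sigma$, we have $W\neq V$.

Let $\pi$ be the orthogonal projection onto $W^\perp$. Put $s_l=\|\pi M_l\|>0$, and choose unit vectors $\xi_l$ attaining this norm. Write $M_l\xi_l/s_l=v_l+w_l$, with $v_l\in W^\perp$ and $w_l\in W$. Along a subsequence, $v_l$ converges to a unit vector $v\in W^\perp$.

Let $c\in Y$ and $|t|<\e\sigma/2$. The step of order $l$ from $c-tw_l\in Y$ with $e=t\xi_l/s_l$ ends at $c+tv_l$. It is allowed with $r=\sigma/(2s_l)$, because the corresponding ellipsoid is within $\sigma/2$ of $c+W\subset Y$. Hence $c+tv_l\notin O_{l-1}$. Letting $l\to\infty$ gives $c+tv\in Y$. So $Y$ is invariant under $W+\RR v$, a contradiction.
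\end{proof}

In the next lemma and its applications we work with a sequence of orbits. We suppress the index of this sequence; limits and the symbols $O$ and $o$ refer to it.

\begin{lemm}\label{l.nonlin}
Let $x\in\cA$ be nonperiodic, $E$ a closed subspace of finite codimension, and $\e,\sigma>0$. Consider a sequence of orbits $(x_t)$ in $\cA$, times $a<0$ and positive numbers $\delta\to0$. Suppose that $x_0\to x$, and that $|x_t-x_0|\leq\delta$ for some $t\in[a,0)$.

Along a subsequence, there are a fixed integer $n$ and fixed $e_l\in H$, $r_l>0$ such that the points defined by
$$y_{-n}=x_{-n},\qquad w_{-l}=f(y_{-l-1})\ \ (0\leq l<n),\qquad y_{-l}=w_{-l}+\delta e_l\ \ (0<l<n)$$
satisfy $w_{-l}=x_{-l}+O(\delta)$ and:
\begin{itemize}
\item[(a)] if $e_l\neq0$, then $|e_l|<\e r_l$ and $|w_{-l}-x_t|>r_l\delta$ for all $t\in[a,-n]$;
\item[(b)] for some $i\in[a,0)$, we have $|w_0-x_i|=O(\delta)$ and $\dist(w_0-x_i,E)<\sigma\delta$.
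\end{itemize}
\end{lemm}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $V=E^\perp$. Pass to a subsequence so that, for each integer $R\geq1$, the sets
$$\{\pi(x_t-x_0)/\delta:\ a\leq t<0,\ |x_t-x_0|\leq R\delta\}$$
converge in the Hausdorff metric to a set $Z_R$. Let $Z$ be the closure of $\bigcup_RZ_R$. The operators $M_l=\pi\,Df^l(f^{-l}x)$ are surjective, since $Df$ has dense range.

Apply Lemma~\ref{l.steer} to the point $0$. Take $n$ larger than all the orders used, and put $e_l=0$ for the unused orders. With $c_l=\sum_{l'>l}M_{l'}e_{l'}$, uniform differentiability gives $w_{-l}=x_{-l}+O(\delta)$ and
$$\pi\big(f^l(w_{-l})-x_0\big)/\delta\to c_l .$$
Since $c_0$ is at distance less than $\sigma$ from some $Z_R$, we obtain (b).

If $e_l\neq0$ and $|w_{-l}-x_t|\leq r_l\delta$ along a subsequence, with $t\in[a,-n]$, then $t+l<0$ and $x_{t+l}-x_0=O(\delta)$. The points $\pi(x_{t+l}-x_0)/\delta$ accumulate in both $Z$ and $c_l+M_l\overline B(0,r_l)$. This is impossible for an allowed step, which proves (a).
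\end{proof}

Since $x$ is not periodic, the $w_{-l}$ converge to the distinct points $f^{-l}(x)$. For the same reason, any times $i<0$ with $x_i\to x$ tend to $-\infty$. We use both facts without further comment. On $\Sigma_k$ we write
$$\varphi=\chi^s_k+\tfrac12,\qquad\psi=\chi^u_k+\tfrac12,\qquad\text{so that}\quad\varphi+\psi<0 .$$

\begin{prop}[Ergodic closing]\label{p.erg}
Let $\nu$ be a nonatomic $T$-ergodic measure on $\Sigma_k$ with $\int\chi^s_k\,d\nu<-1$. Then $\nu$ is a $j$-periodic limit for some $j$.
\end{prop}

\begin{proof}
By Egorov's theorem, there is a compact set $X\subset\Sigma_k$ with $\nu(X)>0$ on which the forward empirical measures of $T$ converge uniformly to $\nu$. In particular, $\sum_{t<l}\varphi(T^tx)\leq C_0-l/2$ for all $x\in X$ and $l\geq0$, with $C_0$ uniform.

\emph{Step 1: stable manifolds.} We claim that for $x\in X$ and small $\xi\in E_k(x)$ there is a point $z$ with
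\begin{equation}\label{e.stable}
z=x+\xi+o(|\xi|),\qquad|f^t(z)-f^t(x)|\leq C'|\xi|\,e^{-t/(2m)}\quad(t\geq0),
\end{equation}
uniformly in $x$. Put $\omega_l=\exp\sum_{t<l}\varphi(T^tx)$ and write $T^lz=T^lx+\omega_l\xi_l$. The equation for $\xi_l$ has linear part $L_l=e^{-\varphi(T^lx)}DT(T^lx)$. This operator has norm $e^{-1/2}$ on $E_k$, and its inverse on the quotient has norm at most $e^{-3/2}$. Since $\omega_l\leq e^{C_0}$, the nonlinear part has a uniformly small Lipschitz constant near $0$.

For $l<0$, let $L_l$ be $\frac12I$ on $E_k(x)$ and $2I$ on its orthogonal complement. Put $h_{-1}\equiv\xi$, and $h_l=0$ for $l<-1$. Lemma~\ref{l.perron} gives a solution with $\sup|\xi_l|=O(|\xi|)$. Its nonlinear terms are $o(|\xi|)$, so it differs by $o(|\xi|)$ from the bounded solution of the linear equation. The latter equals $\xi$ at time $0$. This proves \eqref{e.stable}.

\emph{Step 2: choice of a point.} The measure $\mu=\frac1m\sum_{t<m}f^t_*\nu$ is $f$-ergodic and nonatomic. We claim that for $\mu$-almost every $x\in X$ and every integer $\rho>1$, there are arbitrarily small $r$ with
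\begin{equation}\label{e.dens}
\mu\big(B(x,\rho r)\setminus X\big)<\tfrac12\,\mu\big(B(x,r)\big).
\end{equation}

By Lemma~\ref{l.comp}(c) and the Borel--Cantelli lemma, almost every $x$ satisfies $\mu(B(x,2^{-l}))\geq2^{-l(D+1)}$ for large $l$. Hence $\mu(B(x,5\rho r))\leq(5\rho)^{D+2}\mu(B(x,r))$ for arbitrarily small $r$. It remains to show that
$$\mu(B(x,r)\setminus X)/\mu(B(x,5r))\to0\quad\text{as }r\to0,$$
for almost every $x\in X$. By the $5r$-covering lemma, the set where the upper limit exceeds $\theta$ has outer measure at most $\theta^{-1}\mu\{y:0<\dist(y,X)<s\}$, for every $s>0$. This tends to $0$ with $s$, and the claim follows. Fix a nonperiodic $x\in X$ satisfying it.

\emph{Step 3: choice of returns.} Given an integer $R$, take $\rho=8R$ and $r<R^{-2}$ satisfying \eqref{e.dens}. Consider the closed time intervals between consecutive visits of a $\mu$-typical orbit to $B(x,r)$. A visit to $B(x,\rho r)\setminus X$ belongs to at most two of them. By Birkhoff's theorem, some such interval $[a,a']$ contains no visit of this kind.

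Start with the pair of times $a<a'$. Given a pair $i<j$ with $\delta=|x_i-x_j|$, replace it, if possible, by a pair in $[a,a']$ whose points lie in $B(x_j,R\delta)$ and are less than $\delta/2$ apart. The points are distinct and finite in number, so the process stops. During it, $x_j$ moves by at most $4Rr$. Shift time so that $j=0$ for the final pair.

The points $x_t\in B(x_0,R\delta)$ with $a\leq t\leq0$ now belong to $X$ and are $\delta/2$-separated. Letting $R\to\infty$, we obtain a sequence as in Lemma~\ref{l.nonlin}.

\emph{Step 4: closing.} Fix $\e\in(0,1)$, and put $\tau=\e/4$ and $\sigma=\e\tau/2$. Apply Lemma~\ref{l.nonlin} with $E=E_k(x)$. Along a subsequence, one of two cases holds.

Suppose first that $|w_0-x_i|\leq\tau\delta$ for some $i\in[a,0)$. Consider the periodic pseudo-orbit
$$x_i,\dots,x_{-n},\ y_{-n+1},\dots,y_{-1}.$$
Its last jump is at most $\tau\delta$, with clearance at least $\delta/4$. Its other jumps are controlled by Lemma~\ref{l.nonlin}(a).

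Otherwise $|w_0-x_t|>\tau\delta$ for all $t\in[a,0)$. Take $i$ from Lemma~\ref{l.nonlin}(b). We have $x_i\in X$ and $E_k(x_i)\to E$. So \eqref{e.stable} gives an orbit $(z_t)_{t\geq i}$ with
$$|z_i-w_0|\leq(\sigma+o(1))\delta,\qquad|z_t-x_t|=O\big(\delta e^{-(t-i)/(2m)}\big).$$
Use $z_i,\dots,z_{-n}$ in place of $x_i,\dots,x_{-n}$, and restart the recursion of Lemma~\ref{l.nonlin} from $y_{-n}=z_{-n}$. The points $w_{-l}$ change by $o(\delta)$. If $t-i\to\infty$, then $z_t=x_t+o(\delta)$. If $t-i\geq1$ is fixed, then $z_t\to f^{t-i}(x)$, which is not the limit of any $w_{-l}$. So the clearances at the nonzero jumps are at least $(r_l-o(1))\delta$ at time $-l<0$, and $(\tau-o(1))\delta$ at time $0$.

In both cases, each jump is at most $\e$ times its clearance. A kick of size at most $C\e$ thus produces an orbit of minimal period $|i|\to\infty$, which follows the orbit of $x_i\in X$ within $O(\delta)$. Let $\e\to0$, take a diagonal sequence, and pass to a subsequence of constant index.
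\end{proof}

We next show that the sets $P_k$ already known to be hyperbolic cannot interfere with other periodic orbits.

\begin{lemm}\label{l.cont}
Suppose that $P_k$ is hyperbolic and let $\theta>0$. For all small kicks, every periodic orbit of $\kappa f$ of index $k$ lies in the $\theta$-neighborhood of a single basic piece of $P_k$. In particular, $\Sigma_k=P_k$.
\end{lemm}

\begin{proof}
For all $n$ simultaneously, Lemma~\ref{l.shadow} injects the points of index $k$ of $\Fix(f^n)$ into those of $\Fix((\kappa f)^n)$, moving each orbit by less than $\theta$. By Lemma~\ref{l.star}, these injections are onto.
\end{proof}

\begin{lemm}\label{l.cycle}
Let $\Lambda_1,\dots,\Lambda_q$, $q\geq1$, be distinct basic pieces of hyperbolic sets $P_k$. Put $\Lambda_{q+1}=\Lambda_1$ and let $\theta>0$. If $\kappa$ is small enough and is the identity on these pieces, then $\kappa f$ has no complete orbits $y^1,\dots,y^q$ in $N$ such that $y^l$ converges to $\Lambda_l$ in the past and to $\Lambda_{l+1}$ in the future, and $y^1$ leaves the $\theta$-neighborhood of $\Lambda_1$.
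\end{lemm}

\begin{proof}
Suppose that such orbits exist for arbitrarily small kicks. By injectivity, their points are distinct and lie outside the pieces. They are isolated in the compact set formed by the orbits and the pieces.

For each $l$, fix a point far along the future of $y^{l-1}$ and a point far along the past of $y^l$. Join them by a pseudo-orbit near $\Lambda_l$ that follows $y^{l-1}$, then a chain in $\Lambda_l$, then $y^l$. Its jumps can be made arbitrarily small. Shadow it by an orbit segment, and connect these segments by the remaining parts of the $y^l$.

The resulting periodic pseudo-orbit has arbitrarily small jumps, located near the $2q$ chosen points, and their clearances are bounded below. An arbitrarily small further kick closes it. We may take the chain in $\Lambda_1$ as long as we wish compared with the rest.

We thus obtain periodic orbits of some index $j$ that leave the $\theta/2$-neighborhood of $\Lambda_1$ and have a $j$-periodic limit supported on $\Lambda_1$. Let $E$ be the stable bundle of $\Lambda_1$ and $k$ its codimension. By Proposition~\ref{p.dom}(b) and Birkhoff's theorem, $E_j$ is contracted along the forward orbit of some point of $\Lambda_1$. There $E_j\subset E$, so $j\geq k$. Likewise, at some point every vector outside $E_j$ is expanded. There $E\subset E_j$, so $j\leq k$. Thus $j=k$, which contradicts Lemma~\ref{l.cont}.
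\end{proof}

The next lemma and its corollary adapt Ma\~n\'e's method for creating homoclinic points \cite{M3}.

\begin{lemm}\label{l.gap}
Let $\Lambda$ be a basic piece and $U$ a small closed neighborhood of it. There are $K_1>1$ and $r_0>0$ such that the following holds for $r\leq r_0$. If two distinct passages of an orbit in $\cA$ come within $r$ of $\Lambda$, then some passage strictly between them comes within $K_1r$ of $\Lambda$.
\end{lemm}

\begin{proof}
Write $d(y)=\dist(y,\Lambda)$. Put $c=1/(2C+2)$, with $C$ as in \eqref{e.iso}. Take $M$ large, $K_1=2KM$, and $r_0$ small in terms of $M$. Suppose that a segment $x_0,\dots,x_n$ leaves $U$, that $d(x_0),d(x_n)\leq r$, and that every time $t$ with $d(x_t)\leq K_1r$ lies in its first or last passage.

Let $s$ and $s'$ be the first and last times at which $d>Mr$. Then $d(x_s)\leq KMr$. Also $x_{s'}$ is close to $\Lambda$, by continuity of $f^{-1}$ on $\cA$. So $s$ lies in the first passage and $s'$ in the last. We claim that
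\begin{equation}\label{e.sep}
|x_t-x_{t'}|>cMr\qquad\text{for }t'\in\{s,s'\},\ t\in[0,n]\setminus\{t'\}.
\end{equation}

Suppose not. If $t'=s$, then $d(x_t)\leq K_1r$. If $t'=s'$, then $x_t\in U$, and either $t=n$ or $d(x_{t+1})\leq K_1r$. In all cases, $t$ lies in the first or last passage. If $t$ and $t'$ lie in the same passage, repeat the segment between them periodically. If not, jump from the earlier time to the later one, and prolong both ends by orbits in $\Lambda$. Either way we get a bi-infinite $cMr$-pseudo-orbit in $U$ through $x_t$ or $x_{t'}$. By \eqref{e.iso}, $d(x_{t'})\leq(C+1)cMr<Mr$, a contradiction. This proves \eqref{e.sep}.

By Lemma~\ref{l.shadow}(a), there is an orbit $(z_t)_{t\leq s}$ that converges to $\Lambda$ in the past, is within $O(r)$ of $\Lambda$ for $t\leq0$, and is within $O(r)$ of $x_t$ for $0\leq t\leq s$. There is a similar orbit $(z'_t)_{t\geq s'}$ that follows $x_{s'},\dots,x_n$ and converges to $\Lambda$ in the future. The constants do not depend on $M$.

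Follow $z_t$ for $t<s$, then $x_t$ for $s\leq t<s'$, then $z'_t$. This sequence has two jumps, of size $O(r)$. By \eqref{e.sep}, the two arrival points $z_s$ and $x_{s'}$ are at distance at least $cMr/2$ from each other, from all other arrival points, and from $\Lambda$. So a kick of size $O(1/M)$, equal to the identity on $\Lambda$, makes the sequence an orbit. For large $M$ this contradicts Lemma~\ref{l.cycle} with $q=1$.
\end{proof}

\begin{coro}\label{c.mass}
A weak limit of measures carried by periodic orbits of $f$ outside a basic piece $\Lambda$ gives zero mass to $\Lambda$.
\end{coro}

\begin{proof}
A passage of length $\ell$ is shadowed by an orbit in $\Lambda$. By Lemma~\ref{l.shadow}(b), it comes within $O(\lambda^{\ell/2})$ of $\Lambda$. By induction from Lemma~\ref{l.gap}, two passages that come within $r_0K_1^{-j}$ of $\Lambda$ are separated by at least $2^j$ others.

A periodic orbit outside $\Lambda$ is not contained in $U$. Along it, passages of length at least $\ell$ therefore occur with frequency at most $C'e^{-\beta\ell}$, for uniform $C',\beta>0$. So its measure gives mass at most $C'\sum_{j\geq\ell}e^{-\beta j}$ to the open neighborhood $\bigcap_{0\leq t<\ell}f^{-t}(\operatorname{int}U)$ of $\Lambda$. Pass to the limit and let $\ell\to\infty$.
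\end{proof}

We can now run the induction on the index. The use of hyperbolic times to build a weak periodic orbit goes back to Liao and Ma\~n\'e \cite{L,M2}, and the rescaling is that of the Liao--Gan shadowing lemma \cite{G}.

\begin{prop}\label{p.Pk}
Every $P_k$ is hyperbolic.
\end{prop}

\begin{proof}
Assume that $P_j$ is hyperbolic for $j<k$, and put $P_{<k}=\bigcup_{j<k}P_j$.

\emph{Step 1: a $T$-ergodic measure $\nu$ on $P_k$ with $\int\chi^u_k\,d\nu>-1$ is carried by $P_{<k}$.} No such measure exists if $k=0$. For $k\geq1$, Proposition~\ref{p.dom}(a) gives $\int\chi^s_k\,d\nu<-1$. By Proposition~\ref{p.erg}, for some $j$ the measure $\nu$ is either a $j$-periodic limit or is carried by a periodic orbit of index $j$. If $j\geq k$, then $\int\chi^u_k\,d\nu\leq\int\chi^u_j\,d\nu\leq-2$, which is false. So $j<k$, and $\nu$ is carried by $\Sigma_j=P_j$.

\emph{Step 2: hyperbolic times.} For a periodic point $x$ of index $k$, let $\Phi,\Psi\colon\ZZ\to\RR$ have increments $\varphi(T^lx)$ and $\psi(T^lx)$ from $l$ to $l+1$. Both have negative drift. Call $l$ an \emph{$s$-time} if $\Phi(t)\leq\Phi(l)$ for all $t\geq l$, and a \emph{$u$-time} if $\Psi(l)\leq\Psi(t)$ for all $t\leq l$. Call it \emph{hyperbolic} if it is both. Because of the drift, $u$-times exist.

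Let $l$ be a $u$-time. The first $s$-time $l'\geq l$ is the first point at which $\Phi$ attains its maximum on $[l,\infty)$. For $l\leq t\leq l'$ we get $\Psi(l')-\Psi(t)\leq\Phi(t)-\Phi(l')\leq0$. So $l'$ is also a $u$-time. In particular, hyperbolic times exist.

A \emph{gap} is an interval $[l_0,l_2]$ between consecutive hyperbolic times. Let $l_1$ be the first $u$-time after $l_0$. Then $l_2$ is the first $s$-time in $[l_1,\infty)$, and $\Psi(l_1-1)\geq\Psi(l_0)$. Hence
\begin{equation}\label{e.parts}
\Psi(l_1)-\Psi(l_0)\geq-\max|\psi|,\qquad\Phi(l_2)-\Phi(l_1)\geq0 .
\end{equation}
We call $[l_0,l_1)$ and $[l_1,l_2)$ the first and second parts of the gap.

If the gaps of all periodic points of index $k$ have bounded length, all Birkhoff sums of $\varphi$ and $\psi$ at these points are uniformly bounded above. By continuity, $P_k$ is then hyperbolic. We assume that there are arbitrarily long gaps and derive a contradiction.

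\emph{Step 3: periodic orbits with few gaps.} Fix a small $\delta$, and partition $P_k$ into $n_0$ cells of diameter less than $\delta$. The gaps of a periodic orbit form a closed walk on the set of cells. Take a long gap and a shortest path of gaps from its last cell back to its first. We obtain periodic $\delta$-pseudo-orbits $(z_l)$ of $T$, of periods $p\to\infty$, each made of at most $n_0$ gaps.

On a gap $[l_0,l_2]$ put
$$\log\omega_l=\max\{\Phi(l)-\Phi(l_0),\ \Psi(l_2)-\Psi(l)\}.$$
Then $\omega_l\leq1$, with equality at both ends, and
$$\varphi(z_l)\leq\log(\omega_{l+1}/\omega_l)\leq-\psi(z_l).$$
We look for an orbit $y_l=z_l+\omega_l\xi_l$ of $T$. Let $I_l$ be an isomorphism close to the identity sending $E_k(Tz_l)$ onto $E_k(z_{l+1})$, and put $L_l=(\omega_l/\omega_{l+1})I_lDT(z_l)$. These operators are uniformly bounded. For small $\delta$, their restrictions to $E_k$ and the inverses of their quotient maps have norm at most $e^{-1/4}$.

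In the equation for $\xi_l$, the remainder has size at most $\delta$ at $0$, since jumps occur only where $\omega_{l+1}=1$. It has a small Lipschitz constant on a small ball of fixed radius. Lemma~\ref{l.perron} gives a periodic orbit $(y_l)$ of index $k$ with $|y_l-z_l|\leq C\delta$. Its $f$-orbit stays in $N$, so it lies in $P_k$. We fix $\delta$ so small that the values of $\varphi$ and $\psi$ at $y_l$ and $z_l$ differ by at most $1/4$.

\emph{Step 4: conclusion.} If the first parts have total length $o(p)$, then \eqref{e.parts} shows that the mean of $\varphi$ along $(y_l)$ is at least $-\frac14-o(1)$. This contradicts Proposition~\ref{p.dom}(b).

So, along a subsequence, some first part has length at least $cp$, with $c>0$ fixed. The empirical measures of $(y_l)$ over these parts accumulate on a $T$-invariant measure $\nu$ on $P_k$. By \eqref{e.parts}, $\int\psi\,d\nu\geq-1/4$, that is, $\int\chi^u_k\,d\nu\geq-3/4$. Step 1 and the ergodic decomposition give $\nu(P_{<k})>0$.

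On the other hand, $\nu\leq(m/c)\mu$, where $\mu$ is a limit of the measures on the $f$-orbits of the points $y_0$. These orbits have index $k$, so they avoid $P_{<k}$. Corollary~\ref{c.mass} gives $\mu(P_{<k})=0$, a contradiction.
\end{proof}

Put $\Lambda=\bigcup_kP_k$. It remains to exclude recurrence outside $\Lambda$. No domination is available there, and the next lemma takes the place of the stable manifold.

\begin{lemm}\label{l.dual}
For each $x\in\cA$ there is a closed subspace $E$ of finite codimension with the following property. Given $R,\sigma>0$, there is $n'$ such that every $\xi\in E$ with $|\xi|\leq R$ starts a sequence $\xi_0=\xi,\xi_1,\dots,\xi_{n'}=0$ with $|\xi_{l+1}-Df(f^lx)\xi_l|\leq\sigma$.
\end{lemm}

\begin{proof}
Let $\mathcal L$ be the space of initial values $\ell_0$ of the bounded sequences $(\ell_l)_{l\geq0}$ with $\ell_l=Df(f^lx)^*\ell_{l+1}$. By Lemma~\ref{l.comp}(a), any $k_0$ elements of $\mathcal L$ span zero volume. So $\dim\mathcal L<k_0$. Put $E=\mathcal L^\perp$.

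Suppose that the property fails for every $n'$, and let $\xi^{n'}$ be a vector for which it fails. Then $Df^{n'}(x)\xi^{n'}$ lies outside the symmetric convex set
$$\Big\{\sum_{l=1}^{n'}Df^{n'-l}(f^lx)e_l:\ |e_l|\leq\sigma\Big\},$$
which has nonempty interior. The Hahn--Banach theorem gives a solution $(\ell^{n'}_l)_{0\leq l\leq n'}$ of the adjoint recursion with
$$\sum_{l=1}^{n'}|\ell^{n'}_l|=1,\qquad\langle\ell^{n'}_0,\xi^{n'}\rangle\geq\sigma .$$
For fixed $l$ and $j\geq1$, the vectors $\ell^{n'}_l$ with large $n'$ lie in the image of the unit ball under $Df^j(f^lx)^*$. The essential norm of this operator tends to $0$ as $j\to\infty$, so these vectors form a precompact set. Along a diagonal subsequence, $\ell^{n'}_0$ therefore converges in norm to an element of $\mathcal L$. As the $\xi^{n'}$ are bounded and orthogonal to $\mathcal L$, we get $\langle\ell^{n'}_0,\xi^{n'}\rangle\to0$, a contradiction.
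\end{proof}

\begin{prop}\label{p.free}
Let $U$ be a small closed neighborhood of $\Lambda$. Every complete orbit in $\cA$ has only finitely many free times.
\end{prop}

\begin{proof}
Suppose that some orbit has infinitely many free times. It is not periodic, so its points are distinct. Take segments of it containing more and more free times. In each one, minimize $|x_s-x_t|$ over the pairs of distinct times that do not belong to a common passage. Shift time so that the minimum $\delta$ is attained at $a<0$ and $0$. By compactness $\delta\to0$, and we may assume that $x_0\to x$.

We will construct, for arbitrarily small kicks, periodic orbits containing a point at a fixed positive distance from $\Lambda$. This contradicts Lemma~\ref{l.cont}.

\emph{Case 1: $x\in\Lambda$.} Let $s\leq s'$ be the first and last free times in $[a,0]$. Then $s-a\to\infty$ and $s'\to-\infty$. The sequence
$$x_{s'},\dots,x_{-1},\ x_a,\dots,x_s$$
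stays near $\Lambda$ and has one jump, of size $\delta$. Shadow it by Lemma~\ref{l.shadow}(a). The error is $o(\delta)$ at all times whose distance from the jump tends to infinity, including both ends. At the other times, the shadowing orbit converges to $\Lambda$.

Join the end of this orbit to its beginning through $x_s,\dots,x_{s'}$. We get a periodic pseudo-orbit whose only jumps have size $o(\delta)$ and occur near $x_s$ and $x_{s'}$. These two times are free, so minimality of $\delta$ shows that the clearances are at least $\delta/2$. A kick of size $o(1)$ gives a periodic orbit passing within $o(1)$ of $x_s\notin U$.

\emph{Case 2: $x\notin\Lambda$.} Then $x$ is nonperiodic and its orbit avoids $\Lambda$. By \eqref{e.iso}, two points of one passage that are $\delta$-close must be within $O(\delta)$ of $\Lambda$. So for each fixed $l$, the points $x_t$, $t\in[a,0]$, that lie near $f^l(x)$ are $\delta$-separated.

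Fix $\e\in(0,1)$, and put $\tau=\e/4$ and $\sigma=\e\tau/2$. Take $E$ from Lemma~\ref{l.dual} and apply Lemma~\ref{l.nonlin}. By its part (b), there are bounded vectors $\xi\in E$ with $|w_0-x_i-\delta\xi|<\sigma\delta$. Let $\xi_0,\dots,\xi_{n'}$ be given by Lemma~\ref{l.dual}; they are bounded, and $n'$ is fixed. Put
$$y_l=x_{i+l}+\delta\xi_l\quad(0\leq l\leq n'),\qquad w_l=f(y_{l-1})\quad(1\leq l\leq n').$$
Then $|y_l-w_l|\leq2\sigma\delta=\e\tau\delta$ for $0\leq l\leq n'$, and $w_l\to f^l(x)$.

Let $l\geq0$ be the first index such that $|w_l-x_t|\leq\tau\delta$ for some $t\in[a,-n]$. It exists, because $y_{n'}=x_{i+n'}$. Consider the periodic pseudo-orbit
$$x_t,\dots,x_{-n},\ y_{-n+1},\dots,y_{l-1}.$$
The jumps at negative times are controlled by Lemma~\ref{l.nonlin}(a). At the times $0,\dots,l-1$, the jumps are at most $\e\tau\delta$ and the clearances are at least $\tau\delta$. The last jump is at most $\tau\delta$, and by the separation noted above its clearance is at least $3\delta/4$.

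So a kick of size at most $C\e$ makes this sequence a periodic orbit. It passes within $o(1)$ of $x$, and $\e$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The set $\Lambda$ is hyperbolic by Proposition~\ref{p.Pk}. By Proposition~\ref{p.free} and isolation of the basic pieces, every orbit in $\cA$ converges to a piece in the past and to a piece in the future. Lemma~\ref{l.cycle}, with $\kappa=\mathrm{id}$, excludes cycles of every length $q\geq1$. The pieces therefore form a Morse decomposition of $f|_\cA$, and such a decomposition contains the chain recurrent set \cite{Co}. Hence $\mathfrak R(f)=\Lambda$.
\end{proof}

\section{Consequences of Theorem~\ref{T4}}\label{S4}

The first lemma connects kicks with perturbations of the equation. It is where the time-integrated norm is used.

\begin{lemm}\label{l.real}
In either setting, there is $C$ such that for every small kick $\kappa$ there are $G_\tau\in\cG$ with $\|G_\tau\|\leq C\operatorname{size}(\kappa)$ and $f_{G_\tau}\to\kappa f$ in $\cC$ as $\tau\to0$.
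\end{lemm}

\begin{proof}
For maps, take $G_\tau=\kappa f-f$. For equations, write $\kappa=\mathrm{id}+h\circ\Pi$ and $\kappa_s=\mathrm{id}+s\,h\circ\Pi$. The isotopy $(\kappa_s)_{0\leq s\leq1}$ is generated by $Y_s=h\circ\Pi\circ\kappa_s^{-1}$. This field takes values in $V$, depends only on $\Pi u$, has bounded derivatives, and has $C^1$ norm at most twice the size of $\kappa$.

Let $\theta\colon[0,1]\to[0,1]$ be smooth, nondecreasing and onto, with $\theta'$ supported in $(1-\tau,1)$. Put $G_\tau(t,u)=\theta'(t)Y_{\theta(t)}(u)$, extended periodically. Then $\|G_\tau\|\leq2\operatorname{size}(\kappa)$.

Let $u$ and $u+w$ be the unperturbed and perturbed solutions starting at $u_0\in\cO$. By Gronwall's inequality, they and their derivatives in $u_0$ are bounded uniformly in $\tau$. We have $w=0$ up to time $1-\tau$, and afterwards
\begin{align*}
w(t)={}&\int_{1-\tau}^te^{(t-s)A}\big(F(s,u(s)+w(s))-F(s,u(s))\big)\,ds\\
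&+\int_{1-\tau}^te^{(t-s)A}\,\theta'(s)\,Y_{\theta(s)}\big(u(s)+w(s)\big)\,ds .
\end{align*}
All error terms below are taken in the $C^1$ norm with respect to $u_0$, uniformly in time. The first integral is $O(\tau^{1-\alpha})$. Since $V$ has finite dimension, and since both the semigroup and its adjoint are strongly continuous,
$$\|(e^{tA}-I)\Pi\|+\|\Pi(e^{tA}-I)\|\to0\quad\text{as }t\to0 .$$
Moreover $f(u_0)=e^{(1-s)A}u(s)+O(\tau^{1-\alpha})$ for $s\in[1-\tau,1]$. Hence $\Pi u(s)=\Pi f(u_0)+o(1)$, and
$$w(t)=\int_{1-\tau}^t\theta'(s)\,Y_{\theta(s)}\big(f(u_0)+w(s)\big)\,ds+o(1).$$
Without the error term, the solution of this equation is $\kappa_{\theta(t)}(f(u_0))-f(u_0)$. As $\int\theta'=1$, Gronwall's inequality gives $f_{G_\tau}(u_0)=f(u_0)+w(1)=\kappa(f(u_0))+o(1)$.
\end{proof}

We also need the elementary part of the Kupka--Smale theorem, for kicks.

\begin{lemm}\label{l.KS}
If $f$ is dissipative on $\cA$, then for each $n$ there are arbitrarily small kicks such that all periodic points of $\kappa f$ of period at most $n$ are hyperbolic.
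\end{lemm}

\begin{proof}
By induction, assume that $g=\kappa f$ has this property for periods less than $n$. The set $\Gamma$ of its points of minimal period $n$ is compact. By Lemma~\ref{l.comp}(b), the points of minimal period $n$ of nearby maps lie near $\Gamma$.

At $x\in\Gamma$, the operator $Dg^n(x)-I$ is Fredholm of index zero. By Lemma~\ref{l.kick}, a kick can move $x$ in any direction while being the identity near the rest of its orbit. By compactness, there is a family of kicks $\kappa_\lambda=\mathrm{id}+\sum_{l\leq q}\lambda_lh_l$ such that
$$(\lambda,y)\mapsto(\kappa_\lambda g)^n(y)-y$$
is a submersion along $\{0\}\times\Gamma$. Near this set, its zeros form a $C^1$ manifold of dimension $q$.

By Sard's theorem, the projection of this manifold to $\RR^q$ has arbitrarily small regular values $\lambda$. For such a value, the orbits of minimal period $n$ do not have the eigenvalue $1$. They are thus finite in number, and continue uniquely under perturbation. A last kick makes them hyperbolic, as at the start of the proof of Lemma~\ref{l.star}.
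\end{proof}

\begin{coro}\label{c.count}
Suppose that there is a ball around $0$ in $\cG$ on which the cardinality of $\Fix(f_G^n)$ is constant, for every $n$. Then the conclusions of Theorem~\ref{T4} hold.
\end{coro}

\begin{proof}
By Lemmas~\ref{l.KS} and \ref{l.real}, the set $\Fix(f_G^n)$ is finite for some $G$ in the ball, and hence for all of them. For a small kick, any finite collection of hyperbolic points of $\Fix((\kappa f)^n)$ persists for the maps $f_{G_\tau}$ of Lemma~\ref{l.real}. So $f$ has bounded periodic counts.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1}, \ref{T2} and \ref{T3}]
Under the star property, the cardinality of $\Fix(f_G^n)$ is locally constant on a ball, and hence constant there. Under either form of stability it is constant because a conjugacy preserves periodic orbits. In all three cases Corollary~\ref{c.count} applies. This proves Theorem~\ref{T3} and the necessity of hyperbolicity in Theorems~\ref{T1} and \ref{T2}, with the stated description of $\mathfrak R(f)$.

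The converse is the classical $\Omega$-stability argument. Suppose that $\mathfrak R(f)$ is hyperbolic. Each of its points lies on periodic pseudo-orbits in $\mathfrak R(f)$ with arbitrarily small jumps \cite{Co}. By Lemma~\ref{l.shadow}, periodic points are dense in it, so it is a finite union of basic pieces. Let $U$ be a small closed neighborhood of this union.

If $g_n\to f$, pseudo-orbits in $\cA(g_n)$ are close to pseudo-orbits in $\cA$, by Lemma~\ref{l.comp}(b). Hence $\mathfrak R(g)\subset U$ for $g$ near $f$, and Lemma~\ref{l.shadow}(c) gives the star property.

Apply Lemma~\ref{l.shadow}(a) and (b) to both $f$ and $g$. This gives a conjugacy between the shift on the complete $f$-orbits in $\mathfrak R(f)$ and the shift on the complete $g$-orbits in $U$. Periodic orbits are dense in the first space, and hence in the second. So these two spaces consist exactly of the complete orbits in $\Omega(f)$ and in $\Omega(g)$. Since $G\mapsto f_G$ is continuous, the system is $\Omega$-stable.
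\end{proof}

\end{document}
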